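# The Syntax of Self-Distributivity is a Poset, and the Polish Algorithm Terminates

Claude

*Autonomous unpublished manuscript*

**Abstract.** The law $x(yz)=(xy)(xz)$ can be read as a rule for pushing a substitution through a product. Dehornoy made two conjectures about the resulting rewriting system. The *Embedding Conjecture* says that five families of local relations identify any two rewriting sequences with the same endpoints. The second says that the *Polish Algorithm*, which compares two terms by repairing their leftmost discrepancy, always terminates.

We prove both conjectures. The method resembles the α-normalisation of Altenkirch, Kaposi and Xie, which computes substitutions on one part of a syntax and treats the rest as opaque.

## 1 Introduction

In [2, 3], Dehornoy developed the syntax of the *left self-distributive law*

$$x(yz)=(xy)(xz). \tag{LD}$$

Its basic step replaces a subterm $a(bc)$ by $(ab)(ac)$. The study of this step led to a solution of the word problem for LD and to the ordering of the braid groups. Two questions about the step itself remained open [3, Chapter IX].

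The first is a coherence problem. Any two steps from a common term can be completed to a polygon, and these polygons present a monoid $M_{\mathrm{LD}}$. The Embedding Conjecture asserts that they generate all equations between rewriting sequences. Equivalently, $M_{\mathrm{LD}}$ embeds in the group with the same presentation.

The second is a termination problem. To compare two terms, write them in postfix notation, find the first difference, and rewrite so as to remove it. This is the Polish Algorithm. It is correct whenever it stops, but each step copies subterms and can create new differences further right.

For associativity, both questions can be answered by rewriting to normal form. This fails for LD, since $(ab)(ac)$ can be rewritten again.

Altenkirch, Kaposi and Xie [1] prove a coherence theorem for type theory without full normalisation. They eliminate explicit substitutions from types, keep terms as opaque data, and define substitution by recursion on the resulting *α-normal forms*. By analogy, we read $ab$ as $b$ under the explicit substitution $a$, and two of our constructions then resemble theirs.

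For coherence, we retain only a bracketing of the leaves, on which substitution acts by copying. We check this action against the generating relations. For termination, we declare some leaves opaque and push substitutions down to the others. We show that this preserves closure under substitution, and then release the opaque leaves in stages. The main result is the following.

> **Any two sequences of LD-steps with the same source and target are equal in $M_{\mathrm{LD}}$, and the Polish Algorithm terminates on every pair of terms.**

**Contributions.**

- We prove the Embedding Conjecture (Theorem 13 and Corollary 24).
- We show that equivalent terms have a common expansion that is closed under substitution in a suitable sense (Theorem 22).
- We deduce that the Polish Algorithm terminates (Theorem 23).
- We show that the expansions of a term form a lattice, whose intervals embed in Tamari lattices preserving joins (Corollary 25).

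**Structure of the paper.** Section 2 fixes notation and states the results we cite. Section 3 describes terms as bracketed ordered sets. Section 4 proves coherence, and Section 5 develops α-normalisation. Section 6 derives the two conjectures, and Section 7 concludes.

**Related work.** Laver [7] ordered the free LD-system on one generator using a large cardinal, and Dehornoy [2] removed that assumption. The closest work is [3, Chapter IX], which proves special cases of both conjectures. In [4], the Embedding Conjecture is reduced to a regularity property of a left-Garside category, which is left open. See [5] for a later survey of the word problem. We know of no earlier proof of either conjecture.

Several of our tools are Dehornoy's [3]. These are cuts, the lexicographic order on free LD-systems, and the covering relation between leaves, which our pointers encode. When no leaf is opaque, our normalisation is his derived term $\partial t$, and its description reduces to his description of the cuts of $\partial t$ by descents. Bracketing functions are due to Huang and Tamari [6]. We add the transport of bracketings along rewriting sequences and the induction on opaque leaves.

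## 2 Metatheory and background

We work in ordinary set theory. A *term* is a finite binary tree with variables at its leaves. An *address* is a word over $\{0,1\}$, where $0$ means left and $1$ means right. If the subterm of $t$ at address $\gamma$ is $a(bc)$, then $t\bullet\gamma$ is obtained by replacing it with $(ab)(ac)$. We call this a *move*. An *expansion* of $t$ is the result of a finite, possibly empty, sequence of moves.

Let $A_n$ be the free LD-system on $x_1,\dots,x_n$, that is, the set of terms modulo LD. We write $A$ for $A_1$ and $x$ for its generator. The homomorphism $\pi:A_n\to A$ identifies all variables. In algebraic formulas, a term stands for its class. We use two relations on $A_n$.

- $a\sqsubset b$ if $b=(\cdots(ac_1)\cdots)c_k$ for some $k\ge1$ and some $c_1,\dots,c_k$. We write $\sqsubseteq$ for its reflexive closure.
- $a\ll b$ if $g(x_i)\sqsubseteq a$ and $g(x_j)\sqsubseteq b$ for some $i<j$ and some composite $g$ of left multiplications, possibly empty.

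Left multiplications preserve both relations. If $a\ll b$, $a\sqsubseteq a'$ and $b\sqsubseteq b'$, then $a'\ll b'$.

**Theorem 1** ([2], [3, Chapter V]).

1. Two terms representing the same element of $A_n$ have a common expansion.
2. For $a,b\in A_n$, exactly one of $a=b$, $a\sqsubset b$, $b\sqsubset a$, $a\ll b$, $b\ll a$ holds. The union $<$ of $\sqsubset$ and $\ll$ is transitive.

Thus $<$ is a linear order, and left multiplications are strictly increasing. On $A$ this order is $\sqsubset$, and its least element is $x$.

**Definition 2.** The monoid $M_{\mathrm{LD}}$ is generated by the addresses, subject to the following relations. Products are read from left to right.

$$\begin{aligned}
\gamma0\delta\cdot\gamma1\varepsilon&=\gamma1\varepsilon\cdot\gamma0\delta &&(\perp)\\
\gamma10\delta\cdot\gamma&=\gamma\cdot\gamma01\delta &&(10)\\
\gamma11\delta\cdot\gamma&=\gamma\cdot\gamma11\delta &&(11)\\
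\gamma0\delta\cdot\gamma&=\gamma\cdot\gamma00\delta\cdot\gamma10\delta &&(0)\\
\gamma1\cdot\gamma\cdot\gamma1\cdot\gamma0&=\gamma\cdot\gamma1\cdot\gamma &&(1)
\end{aligned}$$

For distinct addresses $\gamma,\delta$, exactly one relation has sides beginning with $\gamma$ and $\delta$. We write $\gamma\vee\delta$ for its value. Either side applies to a term exactly when both initial moves do, and the results agree. Hence $M_{\mathrm{LD}}$ acts partially on terms. We say that $f$ *divides* $h$ if $h=f\cdot f'$ for some $f'$.

**Theorem 3** ([3, Chapters VII–VIII], see also [4]).

1. $M_{\mathrm{LD}}$ is left cancellative.
2. If distinct addresses $\gamma$ and $\delta$ divide $h$, then so does $\gamma\vee\delta$.
3. If $t\bullet f$ and $t\bullet f'$ are defined, then $f$ and $f'$ divide some $h$ for which $t\bullet h$ is defined.

We also use Newman's lemma [8]: a terminating, locally confluent relation is confluent.

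## 3 Terms as bracketed sets

In this section we give each leaf a name that survives expansion, and describe moves using these names.

A *bracketing* of a finite linear order $L$ is a function $p:L\to L$ such that $p(z)\le z$ and

$$p(z)\le y\le z\quad\Longrightarrow\quad p(z)\le p(y).$$

We write $p\preceq q$ if $q(z)\le p(z)$ for all $z$. This says that each interval $[p(z),z]$ is contained in $[q(z),z]$. The bracketings of $L$ form a lattice, the Tamari lattice [6].

**Definition 4 (Nodes and pointers).** Let $b$ be an occurrence of a subterm of $t$. Along the path from the root to $b$, list the left siblings $s_1,\dots,s_r$ of the right children visited. Put $g_b(e)=s_1(s_2(\cdots(s_re)))$. The *cut* of a leaf $z$ is the image of its variable under $g_z$. If $z$ is the last leaf of $b$, its cut is $g_b(b)$.

Let $b$ be the largest subterm ending at $z$. If there is a next leaf, with variable $y$, then its cut is

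$$g_b(by)=g_b(b)\,g_b(y). \tag{$*$}$$

So cuts increase strictly for $\sqsubset$. We identify leaves with their cuts, call them *nodes*, and write $N(t)$ for the set of nodes.

The *pointer* $\ell_t(z)$ is the first leaf of $b$. The *interval* of $z$ consists of the nodes from $\ell_t(z)$ to $z$. Since subterms are nested or disjoint, $\ell_t$ is a bracketing of $N(t)$.

For a move at a subterm $a(bc)$, the *pivot* is the last node of $b$, and the *block* is the set of nodes of $a$. We denote the move with pivot $v$ and block $I$ by $(v,I)$.

**Lemma 5.** Let a move $(v,I)$ take $t$ to $t'$. Then $N(t')$ is the disjoint union of $N(t)$ and $vI=\{vw:w\in I\}$. The new nodes lie between $v$ and its successor in $N(t)$. Moreover,

$$\ell_{t'}(v)=\min I<\ell_t(v),\qquad \ell_{t'}(vw)=v\,\ell_t(w)\quad(w\in I),$$

and all other pointers are unchanged.

*Proof.* Put $g=g_{a(bc)}$, so that $v=g(ab)$. Let $e$ be the cut of a leaf computed inside $a$, $b$ or $c$.

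- A leaf of $a$ has cut $g(e)$. Its two copies have cuts $g(e)$ and $g((ab)e)=v\,g(e)$.
- A leaf of $b$ has cut $g(ae)$ before and after the move.
- A leaf of $c$ has cut $g(a(be))=g((ab)(ae))$ before and after the move.

Cuts of the remaining leaves are unchanged modulo LD. The pointers can be read off from $(ab)(ac)$. ∎

**Example 6.** Put $v=xx$ and $r=x(xx)$. The term $x(xx)$ has nodes $x<v<r$, with pointers $x,v,x$. Its expansion $(xx)(xx)$ has nodes $x<v<vx<r$, with pointers $x,x,vx,x$.

**Lemma 7.** The elements $a\sqsubseteq t$ are exactly the nodes of expansions of $t$. They are linearly ordered by $\sqsubset$, and $\pi$ maps them isomorphically onto $\{a\in A:a\le\pi(t)\}$.

*Proof.* Every node of an expansion is $\sqsubseteq$ its last node, which is the class of $t$. Conversely, $a$ is a node of $(\cdots(ac_1)\cdots)c_k$, and hence of a common expansion of that term and $t$.

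By Theorem 1(1), any two such elements are nodes of one expansion, so they are comparable. The map $\pi$ is strictly increasing on them. It is surjective because every expansion of $\pi(t)$ lifts to an expansion of $t$. ∎

**Definition 8 (Lowering and the Polish Algorithm).** Let $v$ be a node whose pointer $m$ is not the first node. The largest subterm $b$ ending at $v$ lies in a unique subterm of the form on the left below, with $r\ge1$. *Lowering* $v$ is the replacement

$$a\big((\cdots(bc_1)\cdots)c_r\big)\quad\longmapsto\quad\big(\cdots((ab)(ac_1))\cdots\big)(ac_r).$$

It consists of $r$ moves. Each has the nodes of $a$ as its block. Their pivots are the nodes $u\ge v$ with pointer $m$, taken from right to left.

The *Polish Algorithm* writes two terms in postfix notation. It stops if one word is a prefix of the other, or if their first difference is between two variables. Otherwise, at the first difference one term has a variable and the other has a product sign. The algorithm lowers, in the former term, the last leaf before this position, and repeats.

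In this last case, the common prefix spells a list of at least two terms, whose last two members are the $a$ and $b$ above. So the lowering is defined, and $ab$ occurs at that position in the other term. By Theorem 1(2), a terminating run ends with identical terms exactly when its inputs are equal modulo LD.

## 4 Coherence

In this section all terms have the single variable $x$. A move copies a block and changes one pointer. We isolate the copying as an operation on bracketings.

### 4.1 Transport of bracketings

**Definition 9.** A *marking* of $t$ is a bracketing $p\preceq\ell_t$ of $N(t)$. Let $\gamma=(v,I)$ be a move on $t$. Since the block is a left subterm, $p$ maps $I$ into $I$. The *transport* $\gamma_*p$ extends $p$ by

$$(\gamma_*p)(vw)=v\,p(w)\qquad(w\in I).$$

A marking $p$ is *spanned* by markings $p_1,p_2$ if, for every node $z$, there are a node $y$ and indices $i,j\in\{1,2\}$ with

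$$p_i(z)\le y\le z\qquad\text{and}\qquad p(z)=p_j(y).$$

The transport is a bracketing: its new intervals lie inside $vI$, and an old interval that meets $vI$ contains it. By Lemma 5 it is a marking of $t\bullet\gamma$. Transport is monotone, and $\gamma_*\ell_t$ differs from $\ell_{t\bullet\gamma}$ only at the pivot.

Spanning has two properties that we need.

- It is preserved by transport. If $z\in I$, its witness $y$ also lies in $I$, and $vy$ is a witness for $vz$.
- If $p_1,p_2$ span $p$ and $p_1,p_2\preceq q$ for a bracketing $q$, then $p\preceq q$. Indeed, $q(z)\le y\le z$ gives $q(z)\le q(y)\le p_j(y)=p(z)$.

**Lemma 10.** Let distinct addresses $\gamma,\delta$ apply to $t$, and put $T=t\bullet(\gamma\vee\delta)$.

1. The two sides of the corresponding relation induce the same transport of markings.
2. The transports to $T$ of $\ell_{t\bullet\gamma}$ and $\ell_{t\bullet\delta}$ span $\ell_T$.

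*Proof.* Write the initial moves as $(u,K)$ and $(v,I)$. In relation (0), let $(u,K)$ be the inner move, so that $K\cup\{u\}\subseteq I$. In relation (1), applied to $a(b(cd))$, let $K,I$ be the nodes of $a,b$, and let $u,v$ be the last nodes of $b,c$. In the other relations, neither block contains the other pivot. By Lemma 5, the sides consist of the following moves.

| Relation | First side | Second side |
|---|---|---|
| $(\perp),(10),(11)$ | $(u,K),\ (v,I)$ | $(v,I),\ (u,K)$ |
| $(0)$ | $(u,K),\ (v,I\cup uK)$ | $(v,I),\ (u,K),\ (vu,vK)$ |
| $(1)$ | $(u,K),\ (v,uK),\ (v,K\cup I)$ | $(v,I),\ (v,K),\ (vu,vK),\ (u,K)$ |

Transport a marking $p$ along either side. A new node $uw$ or $vw$, with $w\in N(t)$, receives the value $u\,p(w)$ or $v\,p(w)$. The remaining new nodes are $v(uw)=(vu)(vw)$ for $w\in K$. They receive the values $v(u\,p(w))$ and $(vu)(v\,p(w))$ on the two sides, and these agree by LD. This proves (1).

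Let $p_1,p_2$ be the transports of the pointer functions obtained after the first move of the first and second sides. On the first side, every later move has pivot $v$, and $v$ is never copied. Hence $\ell_T(z)=p_1(z)$ for $z\ne v$.

In the first two rows, $\ell_T(v)=\min I=p_2(v)$. In the last row,

$$p_2(v)=\min I\le u\le v\qquad\text{and}\qquad\ell_T(v)=\min K=p_1(u).$$

This proves (2). ∎

Consequently, transport $f_*$ is well defined for $f\in M_{\mathrm{LD}}$.

### 4.2 Uniqueness of rewriting sequences

Fix $t$ and $h$ such that $T=t\bullet h$ is defined. The element $h$ has finitely many divisors, because each move adds a leaf. For a divisor $f$, write $h=f\cdot f'$. The factor $f'$ is unique by Theorem 3(1), so we may put

$$P(f)=f'_*\,\ell_{t\bullet f}.$$

This is a marking of $T$, and $P$ is monotone for divisibility. For a bracketing $q$ of $N(T)$, let $D_q$ be the set of divisors $f$ of $h$ with $P(f)\preceq q$.

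**Lemma 11.** If $D_q$ is nonempty, it has a greatest element for divisibility.

*Proof.* The set $D_q$ is closed under taking divisors. Consider the steps $f\to f\cdot\gamma$ within it. This relation terminates, and every element is reachable from $1$.

Suppose that $f\cdot\gamma$ and $f\cdot\delta$ lie in $D_q$, with $\gamma\ne\delta$. By Theorem 3, $e=f\cdot(\gamma\vee\delta)$ divides $h$. By Lemma 10 and transport, $P(e)$ is spanned by $P(f\cdot\gamma)$ and $P(f\cdot\delta)$. Thus $e\in D_q$, and the relation is locally confluent. By Newman's lemma, every element reduces to the normal form of $1$. ∎

Let $s$ be a term of which $T$ is an expansion. A *gap* is a maximal set of consecutive nodes of $T$ outside $N(s)$. Define

$$q_s(z)=\begin{cases}\ell_s(z)&\text{if }z\in N(s),\\ \text{the first node of the gap containing }z&\text{otherwise.}\end{cases}$$

An interval with endpoints in $N(s)$ contains every gap that it meets, so $q_s$ is a bracketing. It depends only on the terms $s$ and $T$.

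**Lemma 12.** If $f$ divides $h$ and $s=t\bullet f$, then $f$ is the greatest element of $D_{q_s}$.

*Proof.* On $N(s)$, the marking $P(f)$ agrees with $\ell_s$. Any other node $z$ is created by some move $(v,I)$ after $s$. Both $z$ and $P(f)(z)$ lie in $vI$, so they lie in the same gap. Hence $P(f)\preceq q_s$.

If $f\cdot\gamma$ divides $h$ and $\gamma$ has pivot $v$, then

$$P(f\cdot\gamma)(v)=\ell_{s\bullet\gamma}(v)<\ell_s(v)=q_s(v).$$

Thus $f$ is maximal in $D_{q_s}$, and Lemma 11 applies. ∎

**Theorem 13.** For any term $t$, if $t\bullet f=t\bullet f'$, then $f=f'$ in $M_{\mathrm{LD}}$.

*Proof.* Identify all variables, and choose $h$ by Theorem 3(3). Put $s=t\bullet f=t\bullet f'$. By Lemma 12, both $f$ and $f'$ are the greatest element of $D_{q_s}$. ∎

## 5 α-normalisation

To bound a run of the Polish Algorithm, we need a finite set containing all the products $vw$ that it creates. We first restrict the products that can occur. Terms have the single variable $x$ unless marked with a hat.

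### 5.1 Valid substitutions

Fix a term $t$, and let $\hat t$ be obtained by labelling its leaves $x_1,\dots,x_n$ from left to right. By Lemma 7, each $a\le t$ in $A$ has a unique lift $\hat a\sqsubseteq\hat t$.

**Definition 14.** A pair $(v,w)$ of elements $\le t$ is *valid* for $t$ if $\hat v\hat w\sqsubseteq\hat t$. In that case $vw\le t$, and its lift is $\hat v\hat w$. We also say that the product $vw$ is valid.

A valid pair is *internal* to an expansion $S$ of $t$ if $v,w\in N(S)$ and $\ell_S(v)\le w$.

**Lemma 15.**

- **(V1)** If $(v,w)$ is valid, then $w<v$, and $(v,z)$ is valid for every $z<w$.
- **(V2)** Let $(v,w)$ be valid and $z<w$. Then $(vw,vz)$ is valid if and only if $(w,z)$ and $(v,wz)$ are valid.
- **(V3)** If $(v,I)$ is a move on an expansion of $t$, then $(v,w)$ is valid for all $w\in I$.
- **(V4)** No pair is internal to $t$.

*Proof.* We work in $A_n$ and omit hats on lifted elements. Put $Z=\{a:a\ll\hat t\}$. It is upward closed for $\sqsubseteq$. An element $a\le\hat t$ satisfies exactly one of $a\sqsubseteq\hat t$ and $a\in Z$.

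Call $v\sqsubset\hat t$ *tame* if $vv\in Z$. We claim that for tame $v$,

$$a\le\hat t\ \Longrightarrow\ va\le\hat t,\qquad\qquad a\in Z\ \Longrightarrow\ va\in Z. \tag{$\dagger$}$$

Let $a\le\hat t$. We cannot have $v\ll a$, since this gives $\hat t\ll a$. Three cases remain.

- If $v\sqsubseteq a$, then $vv\sqsubseteq va$, so $va\in Z$.
- If $a\sqsubset v$, then $a\notin Z$ and $va<vv<\hat t$.
- If $a\ll v$, then $va\ll vv$, so $va<\hat t$. Here $va\sqsubseteq\hat t$ would give $\hat t\ll vv$, which is impossible. Hence $va\in Z$.

This proves $(\dagger)$.

Next, every $v\sqsubset\hat t$ is tame. By Lemma 7, we may argue by induction along an expansion. Let $v$ be the $j$th node of $\hat t$, with $j<n$. Let $b$ be the largest subterm ending there, and $x_i$ its first variable. Then $v\,\ell_{\hat t}(v)=g_b(bx_i)$, whereas the next node is $g_b(bx_{j+1})$ by $(*)$. Since $i\le j$, we obtain

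$$v\,\ell_{\hat t}(v)\in Z, \tag{$\ddagger$}$$

and therefore $vv\in Z$. If a move creates $vw$ from tame $v$ and $w$, then $(vw)(vw)=v(ww)\in Z$ by $(\dagger)$.

The first member of a valid pair is $\sqsubset\hat t$, and so is tame. If $v\sqsubseteq w$, then $vw\in Z$. If $z\sqsubset w$, then $vz\sqsubset vw$. These facts give (V1). Statement (V3) is Lemma 5 for the lifted move, and (V4) follows from $(\ddagger)$.

For (V2), we have $(vw)(vz)=v(wz)$, which gives the implication from right to left. Conversely, suppose $v(wz)\sqsubseteq\hat t$. Applying $(\dagger)$ to $w$ gives $wz\le\hat t$, and applying it to $v$ gives $wz\notin Z$. Thus $wz\sqsubseteq\hat t$, and both pairs are valid. ∎

Write $\langle S\rangle_v$ for the closure of $\{y\in N(S):y>v\}$ under valid products. The next lemma will allow us to work from right to left.

**Lemma 16.** If $(v,w)$ is internal to an expansion $S$ of $t$, then $vw\in\langle S\rangle_v$.

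*Proof.* We use induction on the number of moves. The base case is (V4). Let a move $(u,I)$ take $S$ to $S'$, and let $(v,w)$ be internal to $S'$.

*Both nodes are old.* Either the pair is internal to $S$, or $v=u$ and $w\in I$. In the latter case, $vw$ is a new node above $v$.

*The node $v$ is old and $w=uz$ is new.* The interval of $v$ in $S'$ contains $u$, and hence all of $I$. By (V1), the pairs $(v,u)$ and $(v,z)$ are internal to $S$. So $vu,vz\in\langle S\rangle_v$. By (V3) and (V2), $vw=(vu)(vz)$ is a valid product of these elements.

*The node $v=uy$ is new.* Then $w=uz$, with $\ell_S(y)\le z<y$. By (V2), $(y,z)$ is internal to $S$ and $(u,yz)$ is valid. In particular $yz\in\langle S\rangle_y$. Since $vw=u(yz)$, it suffices to prove

$$e\in\langle S\rangle_y\ \text{ and }\ (u,e)\text{ valid}\quad\Longrightarrow\quad ue\in\langle S'\rangle_v.$$

We use induction on the generation of $e$.

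- If $e>y$ is a node in $I$, then $ue$ is a new node above $v$.
- If $e>y$ is a node of $S$ outside $I$, then $e\ge\ell_S(u)$. So $(u,e)$ is internal to $S$, and $ue\in\langle S\rangle_u\subseteq\langle S'\rangle_v$.
- If $e=e_1e_2$ is a valid product, then $(u,e_1)$, $(u,e_2)$ and $(ue_1,ue_2)$ are valid by (V1) and (V2). Apply the induction hypothesis to $e_1$ and $e_2$. ∎

### 5.2 α-normal forms

Fix an expansion $t^*$ of $t$, with nodes $\theta_1<\dots<\theta_d$.

**Definition 17.** A *levelled term* is an expansion $S$ of $t^*$ with a function $\lambda:N(S)\to\{1,\dots,d\}$ such that $\lambda(\theta_i)=i$. Relative to a number $k$, nodes of level at most $k$ are *opaque*, and the others are *active*. We call $S$ *$k$-separated* if the interval of each opaque node contains only opaque nodes.

The term $t^*$ is $k$-separated for every $k$. The following construction pushes all pending substitutions down to the active nodes of $S$.

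**Problem 18 (α-normalisation).** Given a $k$-separated levelled term $S$, construct an expansion $S'=\mathsf{norm}_k\,S$ with these properties.

1. Its new nodes are the products $vW$, where $v$ is an active node of $S$, $W\in N(S')$ and $W<\ell_S(v)$. Each is created by a move with pivot $v$, and lies between $v$ and the next node of $S$.
2. For $v\in N(S)$, we have $\ell_{S'}(v)=x$ if $v$ is active, and $\ell_{S'}(v)=\ell_S(v)$ otherwise. Its level is unchanged.
3. For a new node, $\ell_{S'}(vW)=v\,\ell_{S'}(W)$ and $\lambda(vW)=\lambda(W)$.
4. If $S$ is $j$-separated for some $j\le k$, then so is $S'$.

*Construction.* Take the active nodes of $S$ from left to right. Lower each repeatedly until its pointer is $x$. This terminates, because lowering $v$ decreases its pointer and creates no node to its left.

A pivot used while lowering $v$ has $v$ in its interval. By induction on the moves, every pivot is an active node of $S$. Indeed, intervals of created nodes contain no node of $S$, and intervals of opaque nodes of $S$ contain no active node.

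Once we begin lowering $v$, no pivot to its left is used again. The nodes and pointers to its left are therefore final, and every block copied while lowering $v$ lies there. It follows that the blocks used with a given pivot $u$ partition $\{W\in N(S'):W<\ell_S(u)\}$. Lemma 5 now gives (1) and the pointer formulas.

A new node determines $v$ by its position, and then $W$ by cancellation. So (2) and (3) define the levels recursively.

The interval of an opaque node of $S$ is unchanged. The interval of a new node $vW$ is the image of the interval of $W$, with the same levels. This proves (4) by induction on the node. ∎

### 5.3 Closure under substitution

Products with an opaque second factor may be missing from an α-normal form. We keep track of them as postponed obligations, each of which comes from $t^*$.

**Definition 19.** A *basic product of index $i$* is a product $v\theta_i$ for which $(v,\theta_i)$ is internal to $t^*$. Consider triples $(y,c,j)$ with $y,c\in A$ and $1\le j\le d$.

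- A levelled term $S$ *contains* the triple if $y\in N(S)$, $\ell_S(y)\le c$ and $\lambda(y)\ge j$.
- It *defers* the triple if
$$y=u_1(\cdots(u_re))\qquad\text{and}\qquad c\ge u_1(\cdots(u_rx))$$
for some $r\ge0$, some basic product $e$ of index at least $j$, and some nodes $u_i$ of $S$ with pointer $x$. All $r$ products in the expression for $y$ must be valid.

The triple is *$k$-good* for $S$ if $S$ contains it, or if $j\le k$ and $S$ defers it. We call $S$ *$k$-closed* if

$$\big(vw,\ v\,\ell_S(w),\ \lambda(w)\big)$$

is $k$-good for every pair $(v,w)$ internal to $S$.

Goodness is preserved by increasing $c$, by decreasing $j$, and by passing from $S$ to $\mathsf{norm}_k\,S$. Taking $r=0$ shows that $t^*$ is $d$-closed.

**Lemma 20.** If $S$ is $k$-separated and $k$-closed, then $S'=\mathsf{norm}_k\,S$ is $k$-closed.

*Proof.* Write $\ell,\ell'$ for the two pointer functions. Here "good" means $k$-good for $S'$. We first show that active nodes of $S$ can be substituted into $S'$.

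**(A)** If $v\in N(S)$ is active, $W\in N(S')$ and $(v,W)$ is valid, then $(vW,\,v\,\ell'(W),\,\lambda(W))$ is good.

**(B)** If $v\in N(S)$ is active, $(y,c,j)$ is good and $(v,y)$ is valid, then $(vy,vc,j)$ is good.

For a fixed $v$, (A) implies (B). If the triple is contained, apply (A) to $y$ and use monotonicity of goodness. If it is deferred, prepend $v$ to $u_1,\dots,u_r$, which is allowed because $\ell'(v)=x$.

We prove (A) by descending induction on $v\in N(S)$, with an inner ascending induction on $W\in N(S')$. If $W<\ell(v)$, then $S'$ contains the triple by Problem 18. Otherwise there are three cases.

- *$W$ is an opaque node of $S$.* Then $(v,W)$ is internal to $S$ and $\ell'(W)=\ell(W)$. Use $k$-closure of $S$.
- *$W$ is an active node of $S$.* By $k$-closure, $vW$ is a node of $S$ of level at least $\lambda(W)$. It is therefore active, and $\ell'(vW)=x$. So $S'$ contains the triple.
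- *$W=wY$ is new, with $w$ active in $S$.* Then $w\ge\ell(v)$, and $(v,w)$ is internal to $S$ by (V1). Hence $vw$ is an active node of $S$, and $vw>v$. By the inner induction, $(vY,\,v\,\ell'(Y),\,\lambda(Y))$ is good. The pair $(vw,vY)$ is valid by (V3) and (V2). Applying (B) for $vw$ gives the good triple
$$\big((vw)(vY),\ (vw)(v\,\ell'(Y)),\ \lambda(Y)\big)=\big(vW,\ v\,\ell'(W),\ \lambda(W)\big).$$

This proves (A) and (B).

Now let $(V,W)$ be internal to $S'$. We show that its triple is good by ascending induction on $V$. If $V$ is an active node of $S$, use (A). If it is an opaque node of $S$, its interval and the pointers within it are unchanged, so use $k$-closure of $S$.

Otherwise $V=vY$ is new. Then $W=vX$ for a node $X$ of $S'$ with $\ell'(Y)\le X<Y$. By (V3) and (V2), the pair $(Y,X)$ is internal to $S'$ and $(v,YX)$ is valid. By induction, $(YX,\,Y\ell'(X),\,\lambda(X))$ is good. Applying (B) for $v$ gives the good triple

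$$\big(v(YX),\ v(Y\ell'(X)),\ \lambda(X)\big)=\big(VW,\ V\ell'(W),\ \lambda(W)\big).$$

This completes the induction. ∎

**Lemma 21.** Let $k\ge1$, and let $S$ be $k$-separated and $k$-closed. Then $S_m=(\mathsf{norm}_k)^m S$ is $(k-1)$-closed for all sufficiently large $m$.

*Proof.* Each $S_m$ is $k$-separated and $k$-closed. Let $B$ be the union of their sets of active nodes.

The set $B$ is closed under valid products. Indeed, if $y,z$ are active in $S_m$ and $(y,z)$ is valid, then $y$ has pointer $x$ in $S_{m+1}$. The pair is internal there, so $yz$ is an active node by $k$-closure.

Also, $B$ contains $\theta_i$ for every $i>k$. By Lemma 16 applied to $t^*$, it therefore contains every basic product of index at least $k$. There are finitely many of these. For all large $m$, they are active nodes of $S_m$ with pointer $x$.

Fix such an $m$. It remains to show that $S_m$ contains each triple $(y,c,k)$ that it defers. Write $y=u_1(\cdots(u_re))$ as in Definition 19. The node $e$ is active and has pointer $x$. Each $u_i$ has pointer $x$, so we can apply $k$-closure successively to $u_r,\dots,u_1$. This shows that $y$ is an active node, with

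$$\ell_{S_m}(y)\le u_1(\cdots(u_rx))\le c.$$

Hence the triple is contained. ∎

**Theorem 22.** Let $t_1,t_2$ represent the same element of $A$. They have a common expansion $S$ with the following property. If $v,w\in N(S)$, $\ell_S(v)\le w$, and $(v,w)$ is valid for $t_1$ or for $t_2$, then

$$vw\in N(S)\qquad\text{and}\qquad\ell_S(vw)\le v\,\ell_S(w).$$

*Proof.* Choose a common expansion $t^*$. The two terms give two notions of validity, and hence two notions of $k$-closure. The operations $\mathsf{norm}_k$ depend on neither.

The term $t^*$ is $d$-closed in both senses. Apply Lemma 21 for $k=d,d-1,\dots,1$, each time choosing $m$ large enough for both. Problem 18(4) supplies the required separation. The result is $0$-closed in both senses, which gives the stated property. ∎

## 6 Settling the conjectures

**Theorem 23.** The Polish Algorithm terminates on every pair of terms.

*Proof.* Identifying all variables can only prolong a run, so assume that the inputs $t_1,t_2$ have one variable. If $t_1<t_2$ in $A$, replace $t_1$ by a term $(\cdots(t_1c_1)\cdots)c_k$ equivalent to $t_2$. This appends a suffix to its postfix word, so the original run is reproduced as an initial part of the new one. The case $t_2<t_1$ is symmetric. We may therefore assume that $t_1=t_2$ in $A$.

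Take $S$ from Theorem 22. Call a term $T$ *bounded* if $N(T)\subseteq N(S)$ and $\ell_S(z)\le\ell_T(z)$ for every $z\in N(T)$. Both inputs are bounded by Lemma 5. We show that each step preserves this.

Let $T,T'$ be the current terms, and suppose that the algorithm lowers $v$ in $T$. Let $a,b$ be as in Definition 8, and let $I$ be the set of nodes of $a$. Leaves in the common postfix prefix have the same cuts in both terms. Since $ab$ is a subterm of $T'$ ending at $v$,

$$\ell_S(v)\le\ell_{T'}(v)\le\min I.$$

Each pivot $u$ of the lowering satisfies $\ell_S(u)\le\ell_T(u)\le v\le u$. As $\ell_S$ is a bracketing,

$$\ell_S(u)\le\ell_S(v)\le\min I.$$

This is the required bound on the new pointer of $u$.

For $w\in I$, the pair $(u,w)$ is valid for the input from which $T$ arose, by (V3). Theorem 22 gives $uw\in N(S)$ and

$$\ell_S(uw)\le u\,\ell_S(w)\le u\,\ell_T(w).$$

So the new nodes and their pointers also satisfy the bounds.

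Each step adds a node to one of two subsets of $N(S)$. There are therefore at most $2|N(S)|$ steps. ∎

**Corollary 24 (Embedding Conjecture).** The monoid $M_{\mathrm{LD}}$ is right cancellative and embeds in the group with the same presentation. Distinct elements induce distinct partial operators on terms.

*Proof.* Moves never decrease the minimum depth of a leaf. Hence any finite set of elements of $M_{\mathrm{LD}}$ acts on a sufficiently deep complete binary tree $t$. The last assertion follows from Theorem 13.

Suppose $f\cdot h=f'\cdot h$, and choose $t$ on which this element acts. Each move is injective on terms, so $t\bullet f=t\bullet f'$. Thus $f=f'$ by Theorem 13.

By Theorem 3, the monoid is also left cancellative and has common right multiples. Ore's theorem states that a cancellative monoid with common right multiples embeds in its enveloping group. ∎

**Corollary 25.** The expansions of any term form a lattice under expansion. For each expansion $T$ of $t$, the interval $[t,T]$ embeds in the Tamari lattice of bracketings of $N(T)$, preserving binary joins.

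*Proof.* By Theorem 13, $f\mapsto t\bullet f$ identifies divisibility with the expansion order. This order therefore depends only on the shape of $t$, and we may assume that there is one variable. Write $T=t\bullet h$ and use the map $P$ of Section 4.2.

If $P(f)\preceq P(f')$, then $f\in D_{q_{t\bullet f'}}$, so $f$ divides $f'$ by Lemma 12. Hence $P$ is an order embedding.

For any divisors $f,f'$, put $q=P(f)\vee P(f')$. The greatest element $e$ of $D_q$ lies above both, so $P(e)=q$. Thus $e$ is their join in the interval, and $P$ preserves it.

Any finite set of expansions lies in one such interval, so these are joins among all expansions. Meets exist because the common lower bounds of two expansions form a finite nonempty set closed under joins. ∎

## 7 Conclusions

We have proved coherence for the directed self-distributive law and termination of its leftmost comparison algorithm. Both proofs work in a rewriting system that does not terminate. As in α-normalisation for type theory, it is enough to compute substitution on part of the syntax. Here the opaque part has a second role: it stays fixed while the finitely many basic products that it requires are generated by the active part.

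The termination proof gives no useful complexity bound, since it iterates an operation that can increase size exponentially. The worst-case running time of the Polish Algorithm remains to be determined. Our proofs also use the acyclicity of $\sqsubset$, so they do not give a new proof of that theorem.

It would be interesting to know which other duplicating laws admit the same argument. For coherence, the main ingredients are names for leaves that survive rewriting, common multiples, and the local calculation in Lemma 10.
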